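# The affine mean curvature flow of convex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The gradient flow of affine area is a fourth-order parabolic equation. Andrews proved in 1999 that it turns every closed strictly convex plane curve into an expanding ellipse. We prove the corresponding theorem for surfaces in $\mathbb R^3$, with no symmetry, pinching or smallness assumption. Every smooth closed surface of positive Gauss curvature remains so for all time and approaches an expanding ellipsoid in $C^\infty$. The proof rests on a new scale-invariant monotonicity formula: the total Pick invariant decreases along the flow.

## 1. Introduction

An *ovaloid* is a smooth closed connected surface $X:M\to\mathbb R^3$ of positive Gauss curvature. It has a Blaschke metric $g$ with area form $d\mu$, an inward affine normal $\xi$, an affine shape operator $S$ and a cubic form $A$. Definitions are recalled in Section 2. Put
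$$H=\operatorname{tr}S,\qquad \Omega=\int_M d\mu,\qquad E=\int_M|A|^2\,d\mu .$$
Thus $H$ is the affine mean curvature, equal to $2$ on the unit sphere, $\Omega$ is the affine area, and $E$ is twice the total Pick invariant. By the Maschke–Pick–Berwald theorem [NS], $E=0$ exactly for ellipsoids.

A variation $-\phi\xi$ changes $\Omega$ at the rate $\frac34\int H\phi\,d\mu$. Up to a constant factor, the steepest ascent of affine area is therefore the **affine mean curvature flow**
$$\partial_tX=-H\xi. \tag{1.1}$$

### Previous results

Convergence to ellipsoids is well understood for *second-order* affine flows, where the maximum principle applies. Sapiro–Tannenbaum [ST] and Andrews [A1] treated the affine normal flow, and Loftin–Tsui [LT] classified its ancient solutions. Centro-affine flows were studied by Stancu [St], Ivaki–Stancu [IS] and Jiang–Qu–Yang [JQY].

The last paper is our starting point. It studies global existence, convergence and eternal solutions for a second-order flow that increases centro-affine area. Its introduction recalls that the more natural affine analogue of curve shortening is the gradient flow of affine length. We answer the same three questions for the gradient flow (1.1) of surfaces.

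This flow is of fourth order and has no maximum principle. The best previous result is that of Andrews [A2], who proved global existence and convergence for curves. Jiang–Pan–Zhang [JPZ] recently proved a similar theorem for a related fourth-order flow of origin-symmetric curves. The stationary equation $H=0$ has an extensive theory [C, TW1, TW2, O]. To my knowledge, however, neither global existence nor convergence for general initial data was known for (1.1) in any dimension greater than one.

### New results

**Theorem A.** *For every ovaloid $M_0$, the flow (1.1) has a unique smooth solution by ovaloids $M_t$, $0\le t<\infty$. There are a point $x_\infty\in\mathbb R^3$ and an origin-centred ellipsoid $\mathcal E$ of volume $4\pi/3$ such that the support functions satisfy*
$$\big\|h_{M_t}-\langle x_\infty,\cdot\rangle-(6t)^{1/3}h_{\mathcal E}\big\|_{C^k(S^2)}\le C_k\,t^{-1/6}\qquad(t\ge1,\ k\ge0).$$

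The ellipsoids $x_\infty+(6t)^{1/3}\mathcal E$ form an exact solution. Convergence to it requires no rescaling, affine renormalisation or passage to subsequences.

Write $B=S-\frac12Hg$ and $Z_i=A_{ijk}B_{jk}$. Let $\nabla^\circ B$ be the trace-free, totally symmetric part of $\nabla B$.

**Theorem B.** *Along (1.1),*
$$\frac{dE}{dt}=-\mathcal D,\qquad \mathcal D:=\int_M\Big(|\nabla^\circ B|^2+\big|\tfrac12\nabla H-Z\big|^2\Big)d\mu .$$
*Moreover, $\mathcal D=0$ only for ellipsoids.*

For the third result, put
$$\omega=\frac{\Omega}{4\pi},\qquad \tau(t)=\int_0^t\omega^{-2}\,ds,\qquad \widetilde M=\omega^{-2/3}M_t .$$
The normalised surface $\widetilde M$ has affine area $4\pi$. A tilde denotes a quantity computed on it.

**Theorem C.** *If $E(M_0)\le E_0$, then for $\tau\ge1$ and $k\ge0$,*
$$|\widetilde\nabla^k\widetilde A|+|\widetilde\nabla^k(\widetilde S-\widetilde g)|\le C(k,E_0)\,e^{-3\tau}. \tag{1.2}$$
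*Furthermore, suppose that a solution by ovaloids on $(t_-,t_0]$ has bounded $E$ and is ancient in normalised time, meaning $\int_{t_-}^{t_0}\omega^{-2}dt=\infty$. Then it consists of ellipsoids.*

The constants in (1.2) depend on the initial surface only through $E_0$. The proofs use dimension two in an essential way, and we make no claim about higher dimensions.

### Method and credit

Theorem B comes from an exact cancellation between the Codazzi equation and the affine Gauss equation. It is in the spirit of Calabi's computation of the second variation for affine maximal surfaces [C]. We then show that, once the scale-invariant curvature is large, each further increase by a fixed factor consumes a definite amount of $E$. This rules out singularities at finite and infinite time.

Combining blow-up with a dissipation formula is a familiar method for fourth-order flows; see Kuwert–Schätzle [KS]. Lemma 2.3 adapts an argument used for curves in [JPZ, §4], where total affine curvature and the Blaschke–Santaló inequality control the affine support function.

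## 2. Identities on a single ovaloid

Unless stated otherwise, derivatives, norms and integrals refer to $g$. We use local orthonormal frames and sum over repeated indices.

### 2.1 Structure equations

The Blaschke metric is $g=\kappa^{-1/4}\mathrm{II}$, where $\kappa$ is the Euclidean Gauss curvature, and $\xi=\frac12\Delta X$. The structure equations are [NS]
$$X_{ij}=A_{ijk}X_k+\delta_{ij}\xi,\qquad \xi_i=-S_{ik}X_k,\qquad|\det(X_1,X_2,\xi)|=1. \tag{2.1}$$
Here $S$ is symmetric, and $A$ is totally symmetric and trace-free. This structure is invariant under volume-preserving affine maps.

Put $(a,a')=(A_{111},A_{112})$ and $(b,b')=(B_{11},B_{12})$. Then
$$|A|^2=4(a^2+a'^2),\qquad |B|^2=2(b^2+b'^2),\qquad Z=2(ab+a'b',\ a'b-ab').$$
In these components one checks
$$A_{ikl}A_{jkl}=\tfrac12|A|^2\delta_{ij},\qquad |Z|^2=\tfrac12|A|^2|B|^2. \tag{2.2}$$

Let $K$ be the Gauss curvature of $g$. Substituting (2.1) into $\Delta X_l=(\Delta X)_l+KX_l$ gives
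$$\operatorname{div}A+\tfrac12|A|^2g+S=Kg.$$
Tracing the tangential part of $\xi_{ij}=\xi_{ji}$ gives $\operatorname{div}S=\nabla H+Z$. Hence
$$2K=H+|A|^2,\qquad \operatorname{div}A=-B,\qquad \operatorname{div}B=\tfrac12\nabla H+Z. \tag{2.3}$$
By Gauss–Bonnet,
$$E+\int H=8\pi. \tag{2.4}$$

### 2.2 Support functions

Let $\bar g,\bar\nabla,d\sigma$ be the round metric, connection and measure on $S^2$. For $f\in C^\infty(S^2)$ put
$$Y[f](x)=\bar\nabla f+fx,\qquad r[f]=\bar\nabla^2f+f\bar g .$$
Then $dY[f]=r[f]$. Parametrise $M$ by its outer normal, let $h$ be its support function, and set $r=r[h]$ and $w=(\det r)^{-1/4}$. Then
$$X=Y[h],\quad g=\frac rw,\quad \xi=-Y[w],\quad S=r^{-1}r[w],\quad d\mu=w\det r\,d\sigma. \tag{2.5}$$

For any function $\phi$ we have $Y[w\phi]=-\phi\xi+X_*\nabla\phi$. Differentiating and using (2.1) gives
$$r^{-1}r[w\phi]=\nabla^2\phi+A(\nabla\phi,\cdot,\cdot)+\phi S. \tag{2.6}$$
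The trace of this endomorphism is $\Delta\phi+H\phi$. In particular, the affine support function $\rho=h/w$ satisfies
$$\Delta\rho+H\rho=2. \tag{2.7}$$

### 2.3 A sum of squares

For a trace-free symmetric $m$-tensor $U$, let $\nabla^\circ U$ be the orthogonal projection of $\nabla U$ onto trace-free symmetric $(m+1)$-tensors. We use the following standard Weitzenböck formula.

**Lemma 2.1.** *For $m\ge2$,*
$$\int|\nabla^\circ U|^2=\int\big(|\operatorname{div}U|^2-mK|U|^2\big).$$

*Proof.* Put $a_i=\nabla_iU_{1\dots11}$ and $b_i=\nabla_iU_{1\dots12}$. Every component of $\nabla_iU$ is $\pm a_i$ or $\pm b_i$. With $I$ a multi-index of length $m-1$, expansion gives
$$|\nabla^\circ U|^2=2^{m-2}\big[(a_1-b_2)^2+(a_2+b_1)^2\big]=\nabla_iU_{jI}\,\nabla_jU_{iI}.$$
Integrate by parts twice and use the Ricci identity $[\nabla_i,\nabla_j]U_{iI}=mKU_{jI}$. ∎

**Proposition 2.2.** *On every ovaloid,*
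$$\mathcal D=\int\Big(\tfrac12|\nabla H|^2-H|B|^2\Big), \tag{2.8}$$
$$3\int K|A|^2\le\int|B|^2\le\sqrt{E\,\mathcal D}. \tag{2.9}$$

*Proof.* By (2.2) and (2.3), $2K|B|^2=H|B|^2+2|Z|^2$. Lemma 2.1 with $U=B$ therefore gives
$$\int|\nabla^\circ B|^2=\int\Big(\big|\tfrac12\nabla H+Z\big|^2-2|Z|^2-H|B|^2\Big).$$
Add $\int|\frac12\nabla H-Z|^2$ to both sides. By the parallelogram law, all terms containing $Z$ on the right cancel. This proves (2.8).

The first inequality in (2.9) follows from Lemma 2.1 with $U=A$, since $\operatorname{div}A=-B$. For the second,
$$\int|B|^2=-\int\langle\operatorname{div}A,B\rangle=\int\langle A,\nabla^\circ B\rangle\le\sqrt{E\,\mathcal D}.\qquad∎$$

### 2.4 A centro-affine estimate

**Lemma 2.3.** *On every ovaloid, $\max H>0$ and*
$$\int H^2\le(8\pi+E)\|H\|_\infty+\sqrt E\,\|\nabla H\|_2 .$$

*Proof.* Put the origin at the Santaló point of the enclosed convex body $\mathcal K$. Then $\rho>0$. Integrating (2.7) gives $\int H\rho=2\Omega$, so $\max H>0$.

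The Blaschke–Santaló inequality [Sch] states that $|\mathcal K||\mathcal K^\circ|\le(4\pi/3)^2$ for this origin. By (2.5), $\int\rho=3|\mathcal K|$ and $\int\rho^{-3}=\int_{S^2} h^{-3}d\sigma=3|\mathcal K^\circ|$. Cauchy–Schwarz gives
$$\int\rho^{-1}\le4\pi. \tag{2.10}$$
Put $T=\nabla\log\rho$. Then (2.7) reads
$$H=2\rho^{-1}-|T|^2-\operatorname{div}T. \tag{2.11}$$
Integrating and using (2.4) and (2.10), we obtain $\int|T|^2\le E$. Now multiply (2.11) by $H$ and integrate:
$$\int H^2=\int H\,(2\rho^{-1}-|T|^2)+\int\langle\nabla H,T\rangle .$$
The estimate follows. ∎

*Remark.* The form $d\log\rho$ is the Tchebychev form of [JQY], and (2.10) is the centro-affine isoperimetric inequality. The choice of origin matters. For the unit sphere with the origin at distance $a\in(0,1)$ from its centre, $\int\rho^{-1}=\frac{2\pi}a\log\frac{1+a}{1-a}>4\pi$. The version quoted in [JQY, §6] thus needs a centring hypothesis. We use no result of that paper.

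## 3. The flow and its monotonicity formula

By (2.5), the flow (1.1) is equivalent, up to reparametrisation, to
$$h_t=wH. \tag{3.1}$$
The parametrisation in (1.1) is recovered uniquely by solving an ODE on $S^2$. Equation (3.1) is quasilinear, with leading term $-\frac14w^2r^{ij}r^{kl}\bar\nabla^4_{ijkl}h$, so it is parabolic while $r>0$. Standard theory [MM] gives a unique smooth solution with $r>0$ on a maximal interval $[0,t_{\max})$.

We use the parametrisation of (3.1) from now on. Put
$$N=\nabla^2H+A(\nabla H,\cdot,\cdot)+HS,\qquad \operatorname{tr}N=\Delta H+H^2.$$
Equations (2.5) and (2.6) give
$$r_t=rN,\qquad(\log w)_t=-\tfrac14\operatorname{tr}N,\qquad g_t=N+\tfrac14(\operatorname{tr}N)g, \tag{3.2}$$
$$X_t=X_*\nabla H-H\xi,\qquad (X_*)_t=X_*N,\qquad \xi_t=\tfrac14\big(X_*\nabla\operatorname{tr}N-(\operatorname{tr}N)\xi\big). \tag{3.3}$$
In particular,
$$\Omega'=\tfrac34\int H^2. \tag{3.4}$$

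**Proof of Theorem B.** The mixed volume form
$$V(f_0,f_1,f_2)=\int_{S^2}f_0\,\big\langle\operatorname{cof}r[f_1],\,r[f_2]\big\rangle_{\bar g}\,d\sigma$$
is symmetric in all three arguments. Symmetry in $f_1,f_2$ is algebraic. Symmetry in $f_0,f_2$ holds because $\operatorname{cof}r[f_1]$ is divergence-free.

By (2.5), $\int H\,d\mu=V(w,w,h)$. Using $2\det S=\frac12H^2-|B|^2$, we obtain
$$\begin{aligned}\frac d{dt}\int H\,d\mu&=2V(w_t,w,h)+V(h_t,w,w)\\&=-\frac12\int H(\Delta H+H^2)+2\int H\det S\\&=\int\Big(\tfrac12|\nabla H|^2-H|B|^2\Big).\end{aligned}$$
By (2.4) and (2.8), $E'=-\mathcal D$.

If $\mathcal D=0$, then $B=0$ by (2.9), so $H$ is constant by (2.3). This constant is positive by Lemma 2.3, so $K>0$. Now (2.9) forces $A=0$. ∎

Define
$$Q=\sum_{j=0}^4|\nabla^jA|^{2/(j+1)}+\sum_{j=0}^3|\nabla^jS|^{2/(j+2)},\qquad q(t)=\max_{M_t}Q.$$
Then $H^2\le2Q^2$ and $|K|\le Q$. By (3.4),
$$0\le(\log\omega)'\le\tfrac32q^2. \tag{3.5}$$

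**Scaling.** Multiplying $X$ by $\lambda^{2/3}$ and $t$ by $\lambda^2$ takes solutions to solutions. It multiplies $g$ and $\omega$ by $\lambda$, $H$ and $Q$ by $\lambda^{-1}$, and $\mathcal D$ by $\lambda^{-2}$. It leaves $E$, $\tau$ and $\mathcal D\,dt$ unchanged.

## 4. Local regularity

Say that a family of ovaloids has **bounded geometry** if there are constants $\delta>0$ and $C_k$ with the following property. Every point of every member is the centre of a coordinate disc of radius $\delta$ in which $g,g^{-1},A,S$ have $C^k$ norm at most $C_k$, for every $k$.

Such a family has two properties, with uniform constants.

**(G1)** A geodesic ball of radius $L\ge1$ has area at least $\min(cL,\Omega)$. In particular, an area bound gives a diameter bound.

Indeed, unit balls have area bounded below. If the ball of radius $L$ is not all of $M$, place disjoint unit balls along a minimising geodesic from its centre.

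**(G2)** For $U\in\{A,B,\nabla H\}$, $p\in\{2,4\}$ and $k\ge0$,
$$\|\nabla^kU\|_\infty\le C_k\|U\|_{p}^{3/4}.$$

This follows from the interpolation inequality $\|U\|_{C^k}\le C\|U\|_{L^2}^{3/4}\|U\|_{C^{4k+3}}^{1/4}$ and Hölder's inequality, applied in each coordinate disc.

**Lemma 4.1.** *Consider all solutions on $[-1,0]$ with $Q\le1$. Their time slices for $t\in[-\frac12,0]$ form a family of bounded geometry. On this interval, $q$ has a universal modulus of continuity.*

*Proof.* All constants in this proof are universal. Fix a point $p$ and a time $t_0\in[-\frac12,0]$. After a volume-preserving affine map, $X(p,t_0)=0$ and $(X_1,X_2,\xi)(p,t_0)$ is the standard basis. Equations (2.1), (3.3) and the equation for $g_t$ are unaffected.

*Step 1: a graph of definite size.* Since $|K|\le1$, the exponential map of $g(t_0)$ at $p$ is a local diffeomorphism on the disc $\{|z|<1\}$. Pull the solution back to this disc. Let $e_1,e_2$ be the radially parallel orthonormal frame of $g(t_0)$. Jacobi field estimates give $\partial_{z_i}=e_i+O(|z|^2)$. Since $|g_t|\le C$, the metrics $g(t)$ are uniformly equivalent.

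Consider the matrix $F=(X_*e_1,X_*e_2,\xi)$. By (2.1), it satisfies a linear ODE with bounded coefficients along each ray at time $t_0$. By (3.3), it also satisfies such an ODE in $t$, since $Q\le1$ bounds $N$ and $\nabla\operatorname{tr}N$. Hence
$$F=I+O(|z|+|t-t_0|),\qquad X(0,t)=O(|t-t_0|).$$

Write $X=(y,X^3)$ with $y\in\mathbb R^2$. For small $\varepsilon$ we have $|\partial y/\partial z-I|\le\frac12$ when $|z|\le\varepsilon$ and $t_0-\varepsilon\le t\le t_0$. So $y(\cdot,t)$ is injective on this disc, and its image contains the disc of radius $\varepsilon/2$ about $y(0,t)$. In particular, the exponential map is injective there. For some $\delta>0$, a part of the solution is thus a graph
$$X^3=u(y,t),\qquad |y|<2\delta,\quad t_0-2\delta<t\le t_0 .$$

*Step 2: initial derivative bounds.* Differentiate $X^3=u(y,t)$ covariantly twice and use (2.1). This gives
$$u_{kl}\,y^k_i\,y^l_j=(\xi^3-u_k\xi^k)\,g_{ij}.$$
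Thus $\frac12I\le D^2u\le2I$ if $\varepsilon$ is small.

By (2.1) and $Q\le1$, the tensors $\nabla^jX$ are bounded for $j\le6$. The $j$-th covariant derivative of $u(y,t)$ equals $D^ju(\nabla y,\dots,\nabla y)$ plus a polynomial in lower derivatives of $u$ and in $\nabla^iy$, $i\le j$. Since $\nabla y$ has bounded inverse, induction gives $|D^ju|\le C$ for $j\le6$.

*Step 3: all derivatives.* Put $J=\det D^2u$, and let $(u^{ij})=(D^2u)^{-1}$. For a graph, $\xi^3-u_k\xi^k=J^{1/4}$ and $H=-\frac13Ju^{ij}(J^{-3/4})_{ij}$; see [W, §1]. The flow therefore reads
$$u_t=-J^{1/4}H=-\tfrac14J^{1/2}u^{ij}u^{kl}u_{ijkl}+f(D^2u,D^3u), \tag{4.1}$$
where $f$ is a fixed smooth function.

Step 2 and (4.1) bound $D^2u_t$. So $D^2u$ is Lipschitz in space and time, and by interpolation $D^3u$ is uniformly Hölder continuous in space and time. We may now regard (4.1) as a linear, uniformly parabolic equation with Hölder coefficients and right-hand side. The interior Schauder estimate [Ei] bounds $u$ in $C^{4+\alpha,1+\alpha/4}$ on a smaller backward cylinder.

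Differentiating (4.1) $k$ times in space gives an equation for $D^ku$ with the same principal part. Its other terms involve derivatives of $u$ of order at most $k+3$. By induction, all spatial derivatives of $u$ are bounded on $\{|y|<\delta\}\times(t_0-\delta,t_0]$. Equation (4.1) then bounds all space-time derivatives.

The components of $g,g^{-1},A,S$ are smooth functions of derivatives of $u$, which proves bounded geometry. The functions $|\nabla^jA|^2$ and $|\nabla^jS|^2$ have bounded derivatives in $(y,t)$, and $y(p,t)$ has bounded velocity. Their time derivatives at $(p,t_0)$ are therefore bounded. Since $(p,t_0)$ was arbitrary, $q$ has a universal modulus of continuity. ∎

## 5. Surfaces with small dissipation

**Lemma 5.1.** *Let $\mathcal F$ be a family of ovaloids with bounded geometry and $E\le E_0$.*

*(a) There are $\Omega_0,d_0>0$ such that every member with $\Omega\ge\Omega_0$ and $\max Q\ge\frac18$ has $\mathcal D\ge d_0$.*

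*(b) For each $\varepsilon>0$ there is $d>0$ such that every member with $\Omega=4\pi$ and $E\ge\varepsilon$ has $\mathcal D\ge d$.*

*Proof.* If either statement fails, there is a sequence $M_i$ of counterexamples with $\mathcal D\to0$. In case (a) we may also assume $\Omega\to\infty$.

By (2.9), $\|B\|_2\to0$. Since $H$ is uniformly bounded, (2.8) gives $\|\nabla H\|_2\to0$. By (G2), $B$ and $\nabla H$ tend to zero uniformly with all derivatives.

In case (a), we claim that $\|H\|_\infty\to0$. Otherwise, along a subsequence, $|H(p_i)|\ge c>0$ at some points $p_i$. Then $|H|\ge c/2$ on balls about $p_i$ whose radii tend to infinity. By (G1), their areas tend to infinity. This contradicts Lemma 2.3, which bounds $\int H^2$.

In case (b), the diameters are bounded, so the oscillation of $H$ tends to zero. Also $\max H>0$ by Lemma 2.3.

In both cases, therefore, the negative part $H_-$ tends to zero uniformly. Insert $2K=H+|A|^2$ into (2.9):
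$$\int|A|^4\le\frac23\int|B|^2+E_0\|H_-\|_\infty\longrightarrow0 .$$
By (G2), $A\to0$ uniformly with all derivatives. In case (a) this gives $\max Q\to0$, and in case (b) it gives $E\to0$. Both are contradictions. ∎

## 6. The curvature estimate and global existence

Put
$$\ell(t)=\omega(t)\min\{1,\sqrt{\tau(t)}\},\qquad P(t)=q(t)\,\ell(t).$$
The function $\ell$ is nondecreasing and is positive for $t>0$. The function $P$ is continuous and scale-invariant, and $P(0)=0$.

**Proposition 6.1.** *If $E(M_0)\le E_0$, then $P\le C(E_0)$ on $[0,t_{\max})$.*

*Proof.* Let $\Omega_0,d_0$ be the constants of Lemma 5.1(a) for those slices in Lemma 4.1 that satisfy $E\le E_0$. Put $P_0=\max(2,\Omega_0)$.

Suppose that $P$ reaches a value $P_*\ge P_0$ for the first time at $t_*$. Rescale so that $q(t_*)=\frac14$, and mark values at $t_*$ with a star. Then $\ell_*=4P_*$, so $\omega_*^2\tau_*\ge16P_*^2$.

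Let $[s,t_*]$ be the largest subinterval of $[0,t_*]$ ending at $t_*$, of length at most $1$, on which $\ell\ge\ell_*/2$. On this interval $P\le P_*$, so $q\le\frac12$. By (3.5), we have there
$$\omega\ge e^{-3/8}\omega_*,\qquad \tau_*-\tau\le e^{3/4}\omega_*^{-2}\le P_*^{-2}\tau_*\le\tfrac14\tau_* .$$
Consequently,
$$\ell(s)\ge e^{-3/8}\tfrac{\sqrt3}2\,\ell_*>\tfrac12\ell_* .$$
Since $\ell(0)=0$, maximality forces $s=t_*-1$.

Lemma 4.1 now applies on $[t_*-1,t_*]$. It gives a universal $\eta\in(0,\frac12]$ such that $q\ge\frac18$ on $I_*=[t_*-\eta,t_*]$. On $I_*$ we also have $\Omega\ge4\pi\ell\ge8\pi P_*\ge\Omega_0$. Lemma 5.1(a) gives $\mathcal D\ge d_0$ there. Thus
$$\tfrac14P_*\le P\le P_*\ \text{ on }I_*,\qquad\int_{I_*}\mathcal D\,dt\ge\eta d_0 . \tag{6.1}$$
Both statements are scale-invariant, so they hold on the corresponding time interval of the original solution.

Apply this to each level $P_*=5^jP_0$, $j\ge0$, that $P$ attains. The resulting intervals are disjoint, by the first statement in (6.1). By Theorem B, $\int_0^{t_{\max}}\mathcal D\,dt\le E_0$. Hence at most $E_0/(\eta d_0)$ levels are attained, which bounds $P$. ∎

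We use the following standard fact [Br, Appendix A].

**Metric convergence lemma.** *Let $g(s)$, $a\le s<b\le\infty$, be a smooth family of metrics on a closed manifold. Suppose that $\int_a^b\sup|\nabla^k\partial_sg|\,ds<\infty$ for every $k\ge0$, with norms and derivatives taken in $g(s)$. Then $g(s)$ converges smoothly to a Riemannian metric as $s\to b$.*

**Corollary 6.2.** *We have $t_{\max}=\infty$, and $\tau(t)\to\infty$ as $t\to\infty$.*

*Proof.* Suppose that $t_{\max}<\infty$. Proposition 6.1 bounds $q$ on $[t_{\max}/2,t_{\max})$. After a fixed rescaling, Lemma 4.1 bounds all covariant derivatives of $A$ and $S$ near $t_{\max}$, and hence those of $N$.

By (3.2) and the metric convergence lemma, $g$ converges smoothly as $t\to t_{\max}$. Then $\log w$ converges smoothly by (3.2), and so does $h$ by (3.1). The limit has $r=wg>0$. Short-time existence extends the solution, a contradiction.

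For $t\ge1$ we have $\tau\ge\tau(1)>0$, so Proposition 6.1 bounds $q\omega$. By (3.5), $(\omega^2)'\le3q^2\omega^2\le C$. Thus $\omega^2\le Ct$ for $t\ge1$, and $\tau\to\infty$. ∎

## 7. Convergence

### Proof of Theorem C

Constants in this proof depend only on $E_0$ and on the order of differentiation.

For $\tau\ge\frac12$, Proposition 6.1 gives $q\omega\le C$. By (3.5), $0\le\partial_\tau\log\omega\le C$. Fix $\tau_1\ge1$ and rescale so that $\omega=1$ at $\tau_1$. For $\tau\in[\tau_1-\frac12,\tau_1]$ we then have $c\le\omega\le1$ and $q\le C$. The corresponding $t$-interval has length at least $c^2/2$. Lemma 4.1 applies after one further fixed rescaling. Hence the normalised surfaces with $\tau\ge1$, taken over all solutions with $E(M_0)\le E_0$, form a family of bounded geometry.

For the rest of this proof we work on the normalised surfaces and omit tildes. By scaling, $dE/d\tau=-\mathcal D$.

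By (G2), $\|\nabla^kA\|_\infty\le C_kE^{3/8}$. By (2.3), the same bounds hold for $B=-\operatorname{div}A$ and for $\nabla H=2\operatorname{div}B-2Z$. The diameter is bounded by (G1), and the mean of $H$ is $2-E/4\pi$ by (2.4). Therefore
$$\|\nabla^kA\|_\infty+\|\nabla^k(S-g)\|_\infty\le C_kE^{3/8}\qquad(\tau\ge1). \tag{7.1}$$

By (7.1) and (2.3), there is $\varepsilon>0$ such that $E\le\varepsilon$ implies $K\ge\sqrt8/3$. Let $d$ be the corresponding constant in Lemma 5.1(b). While $\tau\ge1$ and $E\ge\varepsilon$, the quantity $E$ decreases at rate at least $d$. So $E\le\varepsilon$ for $\tau\ge1+E_0/d$. From then on, (2.9) gives
$$\sqrt8\,E\le\int|B|^2\le\sqrt{E\,\mathcal D},$$
and hence $\mathcal D\ge8E$. It follows that
$$E\le C(E_0)\,e^{-8\tau}. \tag{7.2}$$
Together with (7.1), this proves (1.2).

Finally, consider a solution that is ancient in normalised time and has $E\le E_0$. Fix $t$ and apply (7.2) with initial time $s<t$:
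$$E(t)\le C(E_0)\exp\Big(-8\int_s^t\omega^{-2}\,dt'\Big).$$
Letting $s\downarrow t_-$ gives $E(t)=0$, so $M_t$ is an ellipsoid. ∎

### Proof of Theorem A

Global existence and uniqueness were proved in Sections 3 and 6. Constants may now depend on $M_0$.

Put $R=\omega^{2/3}$. Then
$$\widetilde h=h/R,\qquad\widetilde r=r/R,\qquad\widetilde w=R^{1/2}w,\qquad\widetilde H=R^{3/2}H,\qquad dt=R^3d\tau .$$
By (3.4) and (1.2),
$$\beta:=\partial_\tau\log R=\frac1{8\pi}\int\widetilde H^2d\widetilde\mu=2+O(e^{-3\tau}). \tag{7.3}$$
Set $\widehat N=\widetilde N-\beta\widetilde g$. Equations (3.2) become
$$\partial_\tau\widetilde g=\widehat N+\tfrac14(\operatorname{tr}\widehat N)\widetilde g,\qquad\partial_\tau\log\widetilde w=-\tfrac14\operatorname{tr}\widehat N .$$
By (1.2), $\widehat N$ and all its covariant derivatives are $O(e^{-3\tau})$. The metric convergence lemma shows that $\widetilde g$ converges smoothly. Covariant bounds are therefore equivalent to bounds in the fixed spaces $C^k(S^2)$. All error estimates below hold in each of these spaces.

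Integrating the last two equations and using $\widetilde r=\widetilde w\,\widetilde g$, we obtain
$$\widetilde w=w_\infty+O(e^{-3\tau}),\qquad\widetilde r=r_\infty+O(e^{-3\tau}),$$
where $w_\infty>0$ and $r_\infty>0$ are smooth.

By (7.3), $\log R=2\tau+O(1)$. Thus $t$ is comparable to $e^{6\tau}$ for large $\tau$, and $e^{-3\tau}$ is comparable to $t^{-1/2}$. Since $\frac d{dt}R^3=3\beta=6+O(t^{-1/2})$,
$$R=(6t)^{1/3}\big(1+O(t^{-1/2})\big).$$
Therefore
$$h_t=R^{-2}\,\widetilde w\,\widetilde H=2(6t)^{-2/3}w_\infty+O(t^{-7/6}).$$
The error is integrable at infinity. So there is a smooth function $f_\infty$ such that
$$h=(6t)^{1/3}w_\infty+f_\infty+O(t^{-1/6}). \tag{7.4}$$

Apply $r[\,\cdot\,]$ to (7.4) and compare with
$$r=R\,\widetilde r=(6t)^{1/3}r_\infty+O(t^{-1/6}).$$
This gives $r[w_\infty]=r_\infty$ and $r[f_\infty]=0$. The second identity says that $Y[f_\infty]$ is a constant vector $x_\infty$, so $f_\infty=\langle x_\infty,\cdot\rangle$.

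The first identity says that $w_\infty$ is the support function of an ovaloid $\mathcal E$. By (7.4), $\mathcal E$ is the smooth limit of $\widetilde M$. Its cubic form vanishes by (1.2), so it is an ellipsoid.

On $\mathcal E$ the functions $h$ and $w$ both equal $w_\infty$. Thus $X=-\xi$ and $\rho=1$. All affine normal lines of $\mathcal E$ pass through the origin, which is therefore its centre. Its volume is $\frac13\int\rho\,d\mu=4\pi/3$. Equation (7.4) is the asserted expansion. ∎
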